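\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\B}{\mathcal B}
\newcommand{\Nm}{\mathbf N}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}

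\begin{document}

\title[Simple central zeros in higher weight]{On simple central zeros of modular $L$-functions of higher weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Greenberg conjectured that, with finitely many exceptions, the $L$-functions in a Hida family vanish at the central point to order at most one. We prove this for the odd powers of the Hecke character $\psi$ of any CM elliptic curve over $\Q$. The new case is that of root number $-1$: for all but finitely many such $k$, the function $L(\psi^{2k-1},s)$ has a simple zero at $s=k$.

We also prove that every newform of weight at least $4$, trivial character, $2$-power level and root number $-1$ has a simple central zero. This includes all cuspidal eigenforms of level one and weight $2$ modulo $4$.

Both proofs depend on the period orbit theorem recently announced by OpenAI, which we use in place of the conjectural non-degeneracy of the height pairing on Heegner cycles.
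\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Gross--Zagier formula and Greenberg's conjecture}
Let $f=\sum a_n(f)q^n$ be a newform of weight $2k$ and level $N$. All newforms in this paper have trivial character. The functional equation of $L(f,s)$ exchanges $s$ and $2k-s$, so its sign $w(f)$ determines the parity of
\[
r(f):=\ord_{s=k}L(f,s).
\]
Let $K$ be an imaginary quadratic field of odd discriminant $D<-3$ in which all primes dividing $N$ split, and let $\chi_D$ be its character. Then $L(f/K,s):=L(f,s)L(f\otimes\chi_D,s)$ vanishes at $s=k$. For $k=1$, Gross and Zagier \cite{GZ86} proved that
\begin{equation}\label{gz}
L'(f/K,1)=\frac{8\pi^2\langle f,f\rangle}{\sqrt{|D|}}\,\widehat h(y_f),
\end{equation}
where $y_f$ is the $f$-component of a Heegner point in $J_0(N)(K)$. The N\'eron--Tate height $\widehat h$ is positive definite. Hence $y_f\ne0$ implies $r(f)\le1$.

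Zhang \cite{Zha97} extended \eqref{gz} to $k\ge2$, with a Heegner cycle on a Kuga--Sato variety in place of the point. The height pairing on these cycles is only conjectured to be definite. Thus in higher weight the formula does not by itself turn a nonzero cycle into a nonzero derivative. This has been the obstacle to the case $w(f)=-1$ of the following conjecture.

\begin{conjecture}[Greenberg \cite{Gre94}]\label{conj}
All but finitely many of the newforms $f$ of trivial character in a Hida family satisfy $r(f)\le1$.
\end{conjecture}

The first example comes from an elliptic curve $E/\Q$ with complex multiplication. Let $\psi$ be its Hecke character, and let $\psi^{2k-1}$ denote the primitive character attached to its $(2k-1)$-st power. Then $L(\psi^{2k-1},s)=L(f_k,s)$ for a newform $f_k$ of weight $2k$. At any prime of good ordinary reduction, the forms $f_k$ lie in finitely many Hida families.

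\subsection{Previous work on Greenberg's conjecture}
Greenberg \cite{Gre83,Gre85} proved that $L(f_k,k)\neq0$ for all but finitely many $k$ with $w(f_k)=1$. Rohrlich \cite{Roh84} treated both signs for the anticyclotomic twists of $\psi$ of finite order, which have weight two. Howard \cite{How07} showed that a simple zero for one weight two member of a Hida family propagates to almost all weight two members.

In higher weight and sign $-1$, there are results for derivatives of $p$-adic $L$-functions, due to Agboola, Howard and Rubin \cite{AH06} in the CM case and to Castella and Wan \cite{CW20} in the non-CM case. For complex $L$-functions, Vigni \cite{Vig26} obtains higher weight results under conjectural hypotheses on Heegner cycles. Analytic methods address proportions of forms. For example, under the generalized Riemann hypothesis, Iwaniec, Luo and Sarnak \cite{ILS00} obtain a simple zero for a large proportion of the level one eigenforms of sign $-1$. To our knowledge, Conjecture \ref{conj} was not known for any family of sign $-1$.

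\subsection{Statement of the main results}
Our first result is Conjecture \ref{conj} for the forms $f_k$. There is no restriction on the CM field or on the conductor.

\begin{thmx}\label{A}
Let $E/\Q$ be an elliptic curve with complex multiplication, with Hecke character $\psi$. For all but finitely many $k\ge1$,
\[
\ord_{s=k}L(\psi^{2k-1},s)=
\begin{cases}0&\text{if }w(f_k)=1,\\ 1&\text{if }w(f_k)=-1.\end{cases}
\]
\end{thmx}

Our second result does not require complex multiplication and has no exceptions.

\begin{thmx}\label{B}
Let $f$ be a newform of weight $2k\ge4$ and level $2^a$, where $a\geq 0$. Then $L(f/\Q(\sqrt{-7}),s)$ has a simple zero at $s=k$. In particular, if $w(f)=-1$, then $L'(f,k)\ne0$.
\end{thmx}

\begin{remark}
Both theorems are deduced from the period orbit theorem of \cite{OAI26}, stated below as Theorem \ref{orbit}. That work is a recent preprint, and we have not checked its proof. A reader who does not wish to assume it should read Theorems \ref{A} and \ref{B} as conditional on Theorem \ref{orbit}. It is used exactly once, in the proof of Proposition \ref{converse}.
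\end{remark}

\begin{remark}
We obtain no bound for the exceptional $k$ in Theorem \ref{A}. We also do not prove Conjecture \ref{conj} for general Hida families. Theorem \ref{orbit} concerns $2$-adic cohomology, and we use the fact that the $f_k$, with their even coefficients removed, vary $2$-adically.
\end{remark}

\subsection{Symmetric powers}
For a CM elliptic curve one has
\[
L(\Sym^{2n-1}E,s)=\prod_{k=1}^nL(\psi^{2k-1},s-n+k).
\]
By Theorem \ref{A}, the order of this function at $s=n$ differs from $\#\{k\le n:w(f_k)=-1\}$ by a constant once $n$ is large. Sometimes Theorem \ref{B} determines the constant.

\begin{example}
Let $E$ be the curve $y^2=x^3-x$. Every $f_k$ has level $32$, and $w(f_k)=-1$ exactly when $k\equiv0,3\pmod 4$. Since $L(E,1)\ne0$, Theorem \ref{B} gives
\[
\ord_{s=n}L(\Sym^{2n-1}E,s)=\Big\lfloor\frac n4\Big\rfloor+\Big\lfloor\frac{n+1}4\Big\rfloor\qquad\text{for every }n\ge1.
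\]
\end{example}

\subsection{Outline of the proofs of the main results}
We first prove that $L'(f/K,k)\ne0$ whenever the $2$-adic Heegner class of $f$ is nonzero. By the work of Gross and Zagier, the derivative is a combination of logarithms of primes and values of a higher Green function. These values are heights of biextensions, as in Hain \cite{Hai90} and Brylinski \cite{Bry89}. Up to simpler periods, each is a corner entry of a period matrix. A nonzero Heegner class produces a commutator in the Galois Lie algebra which moves the corner entries and nothing else. The orbit theorem then shows that the derivative cannot vanish. The commutator calculation is familiar from $1$-motives \cite{JR87,Ber98}, and the orbit theorem is used in a similar way for Ising integrals in \cite{OIP26}.

Next, we show that the Heegner class is nonzero if the $2$-adic modular function $\sum_{n\text{ odd}}a_n(f)n^{-k}q^n$ has nonzero trace over the Heegner points. Here we follow Bertolini, Darmon and Prasanna \cite{BDP13}, who treat primes of good reduction. Weight two and arbitrary level were treated by Liu, Zhang and Zhang \cite{LZZ18}. We need higher weight and even level, so we give the proof.

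For Theorem \ref{A}, these traces are the moments of finitely many $2$-adic measures. In the spirit of \cite{How07}, we show that each measure is nonzero by evaluating it in weight two, where Rohrlich's theorem applies. For Theorem \ref{B}, the function is congruent to $1/j$ and its trace is a unit. This use of congruences follows Kriz and Li \cite{KL19}.

\section{Periods and the orbit theorem}

We fix embeddings $\Qb\subset\C$ and $\Qb\subset\Qb_2$. Let $K\subset\Qb$ be a number field. The cohomology of a pair of varieties over $K$ has a Betti realization $V_B$, which is a mixed $\Q$-Hodge structure, a de Rham realization $V_{\dR}$, and a $2$-adic realization $V_2=V_B\otimes\Q_2$, on which $\Gal(\Qb/K)$ acts. By a \emph{system} we mean an object obtained from such cohomology groups by Tate twists, direct sums and subquotients. The maps defining the subquotients must respect all three realizations and their comparison isomorphisms.

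A \emph{period matrix} $\Pi$ of a system $V$ is a matrix whose columns express a basis of $V_{\dR}\otimes_K\Qb$ in a basis of $V_B$. Let $G_V$ be the identity component of the smallest algebraic subgroup of $\mathrm{GL}(V_B)$ over $\Q$ whose $\Q_2$-points contain the Galois image.

\begin{theorem}[{\cite[Theorem 7.3]{OAI26}}]\label{orbit}
Let $P$ be a polynomial over $\Qb$ in the entries of a matrix. If $P(\Pi)=0$, then $P(g\Pi)=0$ for every $g\in G_V(\C)$.
\end{theorem}

Our formulation follows the accounts in \cite{ATG26,OIP26,Wan26}. The statement is a consequence of Grothendieck's period conjecture for mixed motives, since $G_V$ lies in the connected motivic Galois group.

\section{CM divisors, biextensions and the Gross--Zagier formula}\label{setup}

In Sections \ref{setup}--\ref{padic} we fix a newform $f$ of weight $2k\ge4$ and level $N$, and an imaginary quadratic field $K$ such that
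\begin{equation}\label{H}
\text{every prime dividing $2N$ splits in $K$.}
\end{equation}
Thus $D\equiv1\pmod 8$ and $\mathcal O_K^\times=\{\pm1\}$.

\subsection{CM divisors}
Let $Y=Y_0(N)$ and $X=X_0(N)$. Let $\V$ be the local system on $Y$ with fibres $(\Sym^{2k-2}H^1(E_x))(k-1)$. It has weight $0$ and a nondegenerate symmetric pairing $(\ ,\ )$. We extend it to $X$ by direct image. Cohomology is always computed on a cover with an auxiliary full level structure of odd level prime to $N$, by taking invariants under the covering group.

Let $\mathcal A$ be the $(2k-2)$-fold fibre power of the universal elliptic curve over that cover. For disjoint finite sets $S,T\subset Y$ defined over $K$, the group $H^1(Y\smallsetminus T,S;\V)$ is cut out of
\[
H^{2k-1}(\mathcal A\smallsetminus\mathcal A_T,\mathcal A_S)(k-1)
\]
by a character of a finite group of automorphisms \cite{Sch90}. It is therefore a system.

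Put $H:=H^1(X,\V)(1)$. This system is pure of weight $-1$, and cup product gives a perfect \emph{alternating} pairing $\langle\ ,\ \rangle:H\times H\to\Q(1)$. Since $\V$ comes from a representation of $\mathrm{PGL}_2$, isogenies induce isometries of its fibres. For $m$ prime to $N$, the resulting Hecke correspondence $t_m$ is self-adjoint on $H$ and acts on cusp forms as $m^{1-k}T_m$. Let $e_f$ be the Hecke idempotent of $f$, and put $V_f:=e_f(H_2\otimes\Qb_2)$. The pairing is nondegenerate on this two-dimensional space. By \eqref{H}, $f$ does not have CM by $K$, so $V_f$ is irreducible under $\Gal(\Qb/K)$ \cite{Rib77}.

Suppose that $E_x$ has CM by an order in $K$, normalized by the action on the tangent space. The endomorphism $\sqrt D$ has trace zero, so it lies in $(\Sym^2H^1(E_x))(1)$. Let $v_x\in\V_x$ be its $(k-1)$-st power. Isogenies carry $v_x$ to $v_{x'}$, and $(v_x,v_x)$ is a nonzero rational number independent of $x$. A \emph{CM divisor} is a nonzero finite sum $A=\sum n_xv_x[x]$ with $n_x\in\Q$. We write $|A|$ for its support.

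Let $\mathfrak p\mid 2$ be the prime of $K$ given by $K\subset\Qb_2$. Choose an ideal $\mathfrak n$ with $\mathcal O_K/\mathfrak n\cong\Z/N\Z$ whose $2$-part is a power of $\mathfrak p$. The \emph{Heegner divisor} is
\[
Z:=\sum_xv_x[x],
\]
where $x=(E_x,E_x[\mathfrak n])$ and $E_x$ runs through the curves with CM by $\mathcal O_K$. It is defined over $K$. If $m$ is not the norm of an ideal of $\mathcal O_K$, then $Z$ and $t_mZ$ have disjoint supports.

\subsection{Biextensions}
Let $A,B$ be CM divisors over $K$ with disjoint supports. Since $k\ge2$, we have $H^0(X,\V)=H^2(X,\V)=0$. The classes in $H^1(X\smallsetminus|B|,\V)(1)$ with residue in $\Q B$ therefore form an extension
\[
0\longrightarrow H\longrightarrow\mathcal E(B)\longrightarrow\Q\longrightarrow0.
\]
Let $\kappa(B)\in H^1(K,H_2)$ be its $2$-adic class. The \emph{Heegner class} of $f$ is
\[
\kappa_f:=e_f\kappa(Z)\in H^1(K,V_f).
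\]

Take the inverse image of $\mathcal E(B)$ in $H^1(X\smallsetminus|B|,|A|;\V)(1)$, and push it out along
\[
(\ \cdot\ ,A):H^0(|A|,\V)(1)\longrightarrow\Q(1).
\]
The result is the \emph{biextension} $\B(A,B)$. Its graded pieces are $\Q(1)$, $H$ and $\Q$, in weights $-2$, $-1$ and $0$. It is a system: the cohomology on $X$ used here is the part of weight at most $0$ of the corresponding cohomology on $Y$, because the cusps contribute in weight $2k-2$.

\begin{lemma}\label{formal}
The following statements hold.
\begin{itemize}
\item[(i)] Under $\langle\ ,\ \rangle$, the extension $W_{-1}\B(A,B)$ is $\mathcal E(A)^\vee(1)$, up to a nonzero rational factor independent of $A$ and $B$.
\item[(ii)] For $m$ prime to $N$, we have $\kappa(t_mZ)=t_m\kappa(Z)$.
\item[(iii)] If moreover $m$ is not a norm, then $\B(Z,t_mZ)$ is isomorphic to its complex conjugate system, by a map which is the identity on $\Q(1)$ and on $\Q$.
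\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is Poincar\'e duality between $H^1(X,|A|;\V)$ and $H^1(X\smallsetminus|A|,\V)$. Part (ii) holds because residues commute with pull-back and trace.

For (iii), complex conjugation replaces $\mathfrak n$ by $\bar{\mathfrak n}$ and $\sqrt D$ by $-\sqrt D$. The Atkin--Lehner involution $w_N$ also replaces $\mathfrak n$ by $\bar{\mathfrak n}$, but it preserves the vectors $v_x$. Thus $\bar Z=\epsilon\,w_NZ$ with $\epsilon=(-1)^{k-1}$, and likewise $\overline{t_mZ}=\epsilon\,w_Nt_mZ$. The required isomorphism is $\epsilon\,w_N$.
\end{proof}

\subsection{Heights and Green functions}
We have $H_\C=\Fil^0H_\C\oplus H_\R$. Hence $1\in\Q$ has a unique real lift $\xi\in\Fil^0\mathcal E(B)_\C$. Lift $\xi$ to $\xi_F\in\Fil^0\B(A,B)_\C$ and to $\xi_\R\in\B(A,B)_\R$. We identify $\Q(1)$ with $2\pi i\Q\subset\C$. Then $\xi_F-\xi_\R$ is well defined in $\C/2\pi i\R$, and we put
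\[
h(A,B):=\operatorname{Re}(\xi_F-\xi_\R).
\]
This is bilinear, and it makes sense for all CM divisors over $\C$ with disjoint supports.

Let $G_k(z,w)$ be the higher Green function on $Y$ \cite[\S II.2]{GZ86}. As a function of $z=x+iy$, it is an eigenfunction of $y^2(\partial_x^2+\partial_y^2)$ with eigenvalue $k(k-1)$, it tends to $0$ at the cusps, and it equals $\log|z-w|^2+O(1)$ near a non-elliptic point $w$. By the maximum principle these properties determine it. Put $G_k(A,B):=\sum n_zn'_wG_k(z,w)$, where $n_z$ and $n'_w$ are the coefficients of $A$ and $B$. The next lemma is known in other formulations \cite{Bry89,Zha97}.

\begin{lemma}\label{green}
There is a constant $c\in\Q^\times$, independent of $A$ and $B$, such that $h(A,B)=c\,G_k(A,B)$.
\end{lemma}

\begin{proof}
We may take $A=v_z[z]$ and $B=v_w[w]$. Over the upper half plane, identify $\V_\R$ with the real polynomials in $\mathsf x$ of degree at most $2k-2$. Then $\Fil^{k-1}$ is spanned by $(\mathsf x-z)^{2k-2}$, and pairing with this polynomial is a constant multiple of evaluation at $z$. Moreover
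\[
v_z=c_0\big((\mathsf x-z)(\mathsf x-\bar z)/y\big)^{k-1}
\]
with a real constant $c_0$. We use this formula to define $v_z$ for every $z$. The vector $v_z$ has type $(0,0)$, so it is orthogonal to $\Fil^1$.

Let $\mathcal V$ be the canonical extension of the de Rham bundle of $\V$. The class $\xi$ does not depend on $z$. It comes from the hypercohomology of
\[
\Fil^1\mathcal V\longrightarrow\Fil^0\mathcal V\otimes\Omega^1_X(\log(w+\text{cusps})).
\]
On the affine curve $X\smallsetminus\{w\}$ it is therefore represented by a form $\eta$ with values in $\Fil^0\mathcal V$. Near $w$ we have $\eta=\eta_w+\nabla s$, where $\eta_w$ has a simple pole with residue $v_w$, and $s$ is a meromorphic section of $\Fil^1\mathcal V$. By the Kodaira--Spencer isomorphism, we may change $\eta$ by an element of $\nabla\Fil^1\mathcal V$ so that
\[
\eta=\phi(z)(\mathsf x-z)^{2k-2}\,dz.
\]
Here $\phi$ is a meromorphic modular form of weight $2k$. It vanishes at the cusps, since $\xi$ has no residue there.

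As $\xi$ is real, $\eta$ has a multivalued primitive $\Phi$ whose periods lie in $2\pi i\V_\R$. The relative classes $\xi_F$ and $\xi_\R$ are represented by $(\eta,0)$ and $(\eta,\Phi(z))$. So up to a fixed rational factor, $h(A,B)$ is the value of the single-valued function
\[
u(z):=(\operatorname{Re}\Phi(z),v_z).
\]
The function $z\mapsto v_z$ is an eigenfunction with eigenvalue $k(k-1)$. Also $(\Phi'(z),\partial_{\bar z}v_z)=0$, because $\partial_{\bar z}v_z$ vanishes at $\mathsf x=z$. Since $\Phi$ is holomorphic, $u$ has eigenvalue $k(k-1)$. Since $(s,v_z)=0$, we have $u(z)=(v_w,v_w)\log|z-w|+O(1)$ near $w$. Finally, at the cusp $\infty$ the function $\operatorname{Re}\Phi$ tends exponentially to a translation invariant polynomial, that is, to a constant. Hence $u=O(y^{1-k})$, and the other cusps are similar. It follows that $u=\frac12(v_w,v_w)G_k(\,\cdot\,,w)$.
\end{proof}

We need only the analytic part of the Gross--Zagier formula. The following statement is \cite[Theorem IV.5.8]{GZ86}, summed over ideal classes and combined with the evaluation of Green functions in \cite[\S II.3]{GZ86}; see \cite[\S V.4]{GZ86}.

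\begin{theorem}[Gross--Zagier]\label{kernel}
There is a cusp form $g_K\in S_{2k}(\Gamma_0(N))$ with real coefficients and the following properties.
\begin{itemize}
\item[(i)] For every newform $f$ of weight $2k$ and level $N$,
\[
L'(f/K,k)=\frac{2^{4k-1}\pi^{2k}}{(2k-2)!\sqrt{|D|}}\,\langle f,g_K\rangle .
\]
\item[(ii)] If $m$ is prime to $N$ and is not the norm of an ideal of $\mathcal O_K$, then $m^{1-k}a_m(g_K)-G_k(Z,t_mZ)$ is a rational linear combination of logarithms of primes.
\end{itemize}
\end{theorem}

\section{The Galois action on biextensions and the central derivative}

The purpose of this section is to pass from the Heegner class to the complex $L$-function.

\begin{proposition}\label{converse}
If $\kappa_f\ne0$, then
\[
\mathcal L:=\frac{L'(f/K,k)}{\pi^{2k}\langle f,f\rangle}
\]
is transcendental. In particular, $L(f/K,s)$ has a simple zero at $s=k$.
\end{proposition}

Since $f$ does not have CM by $K$, there is a prime $q_0\nmid N$, inert in $K$, with $a_{q_0}(f)\ne0$. By strong multiplicity one, $e_f$ is a $\Qb$-linear combination of operators $t_n$ with $n$ prime to $Nq_0$. Multiplying by $t_{q_0}$ and dividing by its eigenvalue, we obtain
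\begin{equation}\label{idem}
e_f=\sum_{m\in I}c_mt_m,\qquad c_m\in\Qb,
\end{equation}
where $I$ is finite and every $m\in I$ is prime to $N$ and exactly divisible by $q_0$. No such $m$ is a norm.

Put $\B_m:=\B(Z,t_mZ)$. Let $J$ be the finite set of primes occurring in Theorem \ref{kernel} (ii) for $m\in I$, and let
\[
V:=\bigoplus_{m\in I}\B_m\ \oplus\ \bigoplus_{\ell\in J}H^1(\mathbb G_m,\{1,\ell\})(1).
\]
Choose bases adapted to this decomposition and to the weight filtration. In $\B_m$, take the first Betti vector to be $2\pi i\in\Q(1)$ and the last to be a lift of $1\in\Q$. Take the last de Rham vector to be a lift $\xi_m\in\Fil^0$ of $1$. Let $\gamma_m$ be the first Betti coordinate of $\xi_m$. We call it the \emph{corner entry} of $\B_m$.

Let $\mathcal F$ be the field generated over $\Qb$ by all entries of the period matrix $\Pi$ of $V$ other than the corner entries $\gamma_m$. It is generated by $2\pi i$, the numbers $\log\ell$ for $\ell\in J$, and the periods of the systems $W_{-1}\B_m$ and $\B_m/W_{-2}$. A different choice of bases of the above kind changes $\gamma_m$ by an element of $\mathcal F$.

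The proof of Proposition \ref{converse} rests on two lemmas.

\begin{lemma}\label{corner}
There is a number $c'\in\Qb^\times$ such that
\[
\mathcal L\in 2\pi i\,c'\sum_{m\in I}c_m\gamma_m+\mathcal F .
\]
\end{lemma}

\begin{proof}
The complex conjugate of a period matrix is a period matrix of the conjugate system. Hence $\mathcal F$ is stable under conjugation, by Lemma \ref{formal} (iii). Conjugation changes the sign of the Betti vector $2\pi i$, so the corner entry of the conjugate of $\B_m$ is $-\bar\gamma_m$. The same lemma now gives
\[
-\bar\gamma_m\in\gamma_m+\mathcal F.
\]

Let $\omega_1,\dots,\omega_r$ be an algebraic basis of $\Fil^0W_{-1}\B_m$. Then $\xi_F=\xi_m+\sum b_j\omega_j$, where the $b_j\in\C$ are determined by requiring $\xi_F$ to be real modulo $W_{-2}$. This is a nonsingular linear system for the real and imaginary parts of the $b_j$, with coefficients in $\mathcal F$. Thus $b_j\in\mathcal F$, and
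\[
h(Z,t_mZ)\in\operatorname{Re}(2\pi i\gamma_m)+\mathcal F=2\pi i\gamma_m+\mathcal F.
\]
By Theorem \ref{kernel} (i) and \eqref{idem}, $\mathcal L$ is a nonzero algebraic multiple of
\[
a_1(e_fg_K)=\sum_{m\in I}c_mm^{1-k}a_m(g_K).
\]
The result follows from Theorem \ref{kernel} (ii) and Lemma \ref{green}.
\end{proof}

Let $\nu_m$ be the endomorphism of $V_B$ which projects to $\B_m$, then to its quotient $\Q$, and then sends $1$ to $2\pi i\in\Q(1)\subset\B_m$.

\begin{lemma}\label{commutator}
If $\kappa_f\ne0$, then there are $\lambda_m\in\Q$ such that $\sum\lambda_m\nu_m\in\Lie G_V$ and $\sum c_m\lambda_m\ne0$.
\end{lemma}

\begin{proof}
Let $\mathfrak g\subset\operatorname{End}(V_2)$ be the Lie algebra of the Galois image. Choose a Frobenius element at an odd prime of good reduction. Its eigenvalues on the graded piece of weight $w$ are Weil numbers of weight $w$, so it splits the weight filtration of $V_2$. Since it normalizes $\mathfrak g$, we obtain a decomposition by weights
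\[
\mathfrak g=\mathfrak g^0\oplus\mathfrak g^{-1}\oplus\mathfrak g^{-2}.
\]

By Lemma \ref{formal} (i), $\mathfrak g$ acts on $\mathcal E(Z)_2$. The ideal $\mathfrak u=\mathfrak g^{-1}\oplus\mathfrak g^{-2}$ consists of the elements which act trivially on the graded pieces. An element $\alpha\in\mathfrak u$ sends every lift of $1$ in $\mathcal E(Z)_2$ to the same vector $u(\alpha)\in H_2$. The map $u:\mathfrak u\to H_2$ is Galois equivariant and vanishes on $\mathfrak g^{-2}$.

Suppose that $e_fu=0$. Then $\mathfrak g$ kills the line of weight $0$ in the push-out of $\mathcal E(Z)_2\otimes\Qb_2$ along $e_f$. An open subgroup of $\Gal(\Qb/K)$ fixes this line pointwise, so $\kappa_f$ restricts to zero on that subgroup. This forces $\kappa_f=0$, a contradiction. Since $V_f$ is irreducible, it follows that $e_fu(\mathfrak g^{-1})$ spans $V_f$. We can therefore choose $\alpha,\beta\in\mathfrak g^{-1}$ with
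\begin{equation}\label{nondeg}
\langle u(\alpha),e_fu(\beta)\rangle\ne0.
\end{equation}

By Lemma \ref{formal} (i) and (ii), $\alpha$ acts on the graded space $\B_m\otimes\Q_2$ by
\[
1\longmapsto t_mu(\alpha),\qquad y\longmapsto\delta\,\langle u(\alpha),y\rangle\quad(y\in H_2),
\]
where $\delta\in\Q^\times$ is independent of $m$ and $\alpha$. The same holds for $\beta$. Since $t_m$ is self-adjoint and the pairing is alternating, $[\alpha,\beta]$ sends $1$ to
\[
\delta\langle u(\alpha),t_mu(\beta)\rangle-\delta\langle u(\beta),t_mu(\alpha)\rangle=2\delta\langle u(\alpha),t_mu(\beta)\rangle .
\]
Both $\alpha$ and $\beta$ vanish on the summands indexed by $J$, which have only even weights. Hence $[\alpha,\beta]=\sum\lambda'_m\nu_m$ with $\lambda'_m\in\Q_2$, and $\sum c_m\lambda_m'\ne0$ by \eqref{idem} and \eqref{nondeg}.

Finally, $\mathfrak g\subset\Lie G_V\otimes\Q_2$. So $[\alpha,\beta]$ lies in the $\Q_2$-span of the rational vector space $\Lie G_V\cap\bigoplus\Q\nu_m$. The linear form $\sum c_m\lambda_m$ cannot vanish identically on that space.
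\end{proof}

\begin{proof}[Proof of Proposition \ref{converse}]
Let $\nu=\sum\lambda_m\nu_m$ be as in Lemma \ref{commutator}. Since $\nu^2=0$, we have $1+s\nu\in G_V(\C)$ for all $s\in\C$. Replacing $\Pi$ by $(1+s\nu)\Pi$ adds $s\lambda_m$ to $\gamma_m$ and leaves every other entry unchanged.

Suppose that $\gamma:=\sum c_m\gamma_m$ is a root of a nonzero polynomial $Q$ over $\mathcal F$. After clearing denominators, the coefficients of $Q$ are polynomials over $\Qb$ in the unchanged entries. Theorem \ref{orbit} gives
\[
Q\Big(\gamma+s\sum c_m\lambda_m\Big)=0\qquad\text{for all }s\in\C,
\]
which is impossible. Thus $\gamma$ is transcendental over $\mathcal F$. By Lemma \ref{corner}, so is $\mathcal L$.
\end{proof}

\section{Heegner classes and $2$-adic modular functions}\label{padic}

Let $N'$ be the odd part of $N$. Let $U$ be the ordinary locus of $X_0(N')$ over $\Q_2$, including the cuspidal discs. We recall some facts from \cite{Kat73}.
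\begin{itemize}
\item The affinoid $U$ has smooth, geometrically irreducible reduction. The supremum norm of a function on $U$ is that of its $q$-expansion at $\infty$.
\item The canonical subgroup embeds $U$ in $X_0(2^aN')$ for every $a$, preserving $q$-expansions. This embedding overconverges.
\item Division by the canonical subgroup of order $2$ is an overconvergent lift $\varphi:U\to U$ of Frobenius. On $q$-expansions it is $q\mapsto q^2$.
\end{itemize}
By our choice of $\mathfrak n$, the points of $|Z|$ lie in $U$. They are canonical lifts, and $\varphi$ permutes them. Put
\[
f^\flat:=\sum_{n\text{ odd}}a_n(f)q^n,\qquad F_f:=\sum_{n\text{ odd}}a_n(f)n^{-k}q^n.
\]

\begin{proposition}\label{trace}
The series $F_f$ is the $q$-expansion of a rigid analytic function on $U$. If $\sum_{x\in|Z|}F_f(x)\ne0$, then $\kappa_f\ne0$.
\end{proposition}

For a form $g$ of weight $2k$, let $\omega_g$ be the associated differential with values in $\mathcal V$. We begin with the calculation of \cite{Col96} and \cite[\S3]{BDP13}.

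\begin{lemma}\label{primitive}
The series $F_f$ is a rigid analytic function on $U$. There is an overconvergent section $\Psi$ of $\mathcal V$ on $U$ with $\nabla\Psi=\omega_{f^\flat}$, and
\[
(\Psi(x),v_x)=c''F_f(x)\qquad(x\in|Z|),
\]
where $c''\ne0$ is independent of $x$.
\end{lemma}

\begin{proof}
The overconvergent de Rham cohomology of $U$ with coefficients in $\mathcal V$, with logarithmic poles at the cusps, is finite dimensional. On it, a multiple of the trace along $\varphi$ is a left inverse of Frobenius, so the trace is bijective. On differentials $\omega_g$ the trace is a multiple of Atkin's operator $U_2$, which kills $f^\flat$. Hence $\omega_{f^\flat}=\nabla\Psi$ for an overconvergent section $\Psi$.

Let $d=2k-2$. The unit root splitting decomposes $\Psi$ into $2$-adic modular forms $\Psi_j$ of weight $d-2j$, for $0\le j\le d$. On the Tate curve, let $\omega$ be the canonical differential, $\theta=q\,d/dq$ and $\eta=\nabla_\theta\omega$. Then $\eta$ is horizontal and spans the unit root line, and $\Psi=\sum\Psi_j\omega^{d-j}\eta^j$. The equation for $\Psi$ reads
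\[
\theta\Psi_0=f^\flat,\qquad\theta\Psi_{j+1}=-(d-j)\Psi_j\quad(0\le j<d).
\]
Thus $\Psi_j$ has no constant term for $j<d$. It follows that the weight zero component $\Psi_{k-1}$ is a nonzero rational multiple of $F_f$.

At $x\in|Z|$, the unit root splitting is the splitting into $K$-eigenlines. So $v_x$ is a fixed nonzero multiple of $(\omega_x\eta_x)^{k-1}$, where $\omega_x,\eta_x$ is a symplectic eigenbasis. Pairing with $v_x$ selects the component $\Psi_{k-1}$.
\end{proof}

To allow even $N$, we use the following functoriality of $p$-adic Hodge theory. Let $W'\subset W$ be a closed immersion of smooth varieties over $\Q_2$. The potentially semistable comparison theorem makes $H^i_{\dR}(W,W')\otimes\Qb_2$ a Weil--Deligne representation. A Galois equivariant map between subquotients of such \'etale cohomology groups induces a map which respects this structure and the Hodge filtration.

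\begin{theorem}[\cite{Bei13,CN25,Sha25}]\label{HK}
Let $(\mathfrak U,\mathfrak U')$ be a smooth pair over $\Z_2$, and suppose that its overconvergent generic fibre maps to $(W,W')$. Then the pull-back
\[
H^i_{\dR}(W,W')\otimes\Qb_2\longrightarrow H^i_{\mathrm{rig}}(\mathfrak U_{\mathbb F_2},\mathfrak U'_{\mathbb F_2})\otimes\Qb_2
\]
is a map of Weil--Deligne representations. The target has its usual Frobenius, and trivial inertia and monodromy.
\end{theorem}

This is the functoriality of the Hyodo--Kato complex and the Hyodo--Kato isomorphism for smooth dagger varieties \cite{CN25}. That complex computes rigid cohomology in the case of good reduction, and for algebraic varieties it agrees with the complex in the comparison theorem of \cite{Bei13}; see \cite{Sha25}. The statement for pairs follows by taking cones.

\begin{proof}[Proof of Proposition \ref{trace}]
Assume that $\kappa_f=0$. We work over $K_{\mathfrak p}=\Q_2$, with coefficients in $\Qb_2$. Push out $H^1(X,|Z|;\V)$ along $(\ \cdot\ ,Z)$ and take the inverse image of the $f$-part. This gives an extension of $V_f(-1)$ by the trivial representation $\mathbf 1$, which splits by Lemma \ref{formal} (i). Its de Rham realization $\mathcal D$ therefore has a retraction $r:\mathcal D\to\mathbf 1$ which respects the filtration and the Weil--Deligne structure. The relative class $\widetilde\omega=(\omega_f,0)$ lies in $\Fil^k\mathcal D$. Since $k>0$, we have $\widetilde\omega\in\ker r$.

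Let $U^\circ$ be $U$ without its cuspidal discs. Let $\mathcal R$ be the push-out along $(\ \cdot\ ,Z)$ of the overconvergent cohomology $H^1(U^\circ,|Z|;\mathcal V)$. As $\mathcal V$ has no nonzero overconvergent horizontal section, $\mathcal R$ contains $\mathbf 1$. Apply Theorem \ref{HK} to the pair $(\mathcal A,\mathcal A_{|Z|})$ and to the corresponding pair over the ordinary locus of level $N'$. It shows that restriction
\[
\rho:\mathcal D\longrightarrow\mathcal R
\]
commutes with Frobenius and kills the image of the monodromy operator.

The Weil--Deligne representation $\ker r$ is that of $V_f(-1)$. By \cite{Sai97}, it satisfies the weight-monodromy property with weight $1$. So the eigenvalues of Frobenius on the cokernel of monodromy have complex absolute value $\sqrt2$ or $2$. In particular, $1$ is not an eigenvalue on $\rho(\ker r)$, and
\begin{equation}\label{meet}
\rho(\ker r)\cap\mathbf 1=0.
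\end{equation}

Frobenius acts on $\omega_g$ as a nonzero constant times the substitution $q\mapsto q^2$. By the Euler product at $2$, there is a polynomial $P$ such that $P(\varphi)\omega_f=\omega_{f^\flat}$ as differentials. Since $\varphi$ preserves $|Z|$, it acts on the relative de Rham complex. Lemma \ref{primitive} now gives, in $\mathcal R$,
\[
P(\varphi)\rho(\widetilde\omega)=(\nabla\Psi,0)=(0,-\Psi|_{|Z|}).
\]
The left side lies in $\rho(\ker r)$. The right side lies in $\mathbf 1$, where it is a nonzero constant times $\sum_{x\in|Z|}F_f(x)$. By \eqref{meet}, this sum vanishes.
\end{proof}

Propositions \ref{converse} and \ref{trace} together give the criterion that we will apply.

\begin{corollary}\label{criterion}
Let $f$ be a newform of weight $2k\ge4$, and let $K$ satisfy \eqref{H}. If $\sum_{x\in|Z|}F_f(x)\ne0$, then $L(f/K,s)$ has a simple zero at $s=k$. In particular, $r(f)\le1$.
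\end{corollary}

\section{Families of theta series and the proof of Theorem \ref{A}}

Let $E$ have conductor $N_E$ and CM field $M$. After an isogeny, we may assume that $E$ has CM by $\mathcal O_M$. The field $M$ has class number one. Fix an integer $k_0$ with $2\le k_0\le25$. It suffices to prove Theorem \ref{A} for $k=k_0+24t$ with $t\ge0$.

For an ideal $\mathfrak a=(\alpha)$ of $\mathcal O_M$ of odd norm, put
\[
\lambda(\mathfrak a):=\psi^{2k_0-1}(\mathfrak a)\,\Nm\mathfrak a^{-k_0},\qquad\tau(\mathfrak a):=(\alpha/\bar\alpha)^{24}.
\]
The orders of $\mathcal O_M^\times$ and $(\mathcal O_M/4)^\times$ divide $24$. Hence $\tau$ is well defined and takes values in the norm one subgroup of $1+4(\mathcal O_M\otimes\Z_2)$. The closure $\Gamma$ of its image in $\Qb_2^\times$ is therefore isomorphic to $\Z_2$.

Since $\psi((\alpha))/\alpha\in\mathcal O_M^\times$, we have $\tau=\psi^{48}\Nm^{-24}$. So the forms $f_{k_0+24t}$ all have the same level. Let $N'$ be its odd part, and let $U$ be as in Section \ref{padic}. For a continuous function $\phi:\Gamma\to\C_2$, put
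\[
\Theta_\phi:=\sum_{\Nm\mathfrak a\text{ odd}}\lambda(\mathfrak a)\,\phi(\tau(\mathfrak a))\,q^{\Nm\mathfrak a}.
\]
If $\phi(z)=z^t$, then $\Theta_\phi=F_{f_k}$ with $k=k_0+24t$.

\begin{lemma}\label{measure}
For every $\phi$, the series $\Theta_\phi$ is a rigid analytic function on $U$ of norm at most $\sup|\phi|$.
\end{lemma}

\begin{proof}
The coefficients of $\Theta_\phi$ are bounded by $\sup|\phi|$. For polynomials $\phi$, the claim follows from Proposition \ref{trace}. Polynomials are dense in the continuous functions on the compact set $\Gamma\subset\C_2$. The general case follows because the $q$-expansion map is an isometry.
\end{proof}

\begin{lemma}\label{weighttwo}
There are a character $\phi_0$ of $\Gamma$, a newform $g$ of weight two, and an imaginary quadratic field $K$ with the following properties.
\begin{itemize}
\item[(i)] The level of $g$ is $2^aN'$ with $a\ge2$, and $\Theta_{\phi_0}=\sum_{n\geq1}a_n(g)n^{-1}q^n$.
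\item[(ii)] Every prime dividing $2N_E$ splits in $K$, and $L'(g/K,1)\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\Gamma\cong\Z_2$, there are infinitely many continuous characters $\phi$ of $\Gamma$ such that $\phi(z)^{24}=z^{1-k_0}$ near $1$. For each of them, define
\[
\chi(\mathfrak a):=\big(\psi(\mathfrak a)/\psi(\bar{\mathfrak a})\big)^{k_0-1}\phi(\tau(\mathfrak a))
\]
on ideals prime to $2N_E$. If $\alpha\equiv1\pmod{2^bN_E}$ with $b$ large, then $\chi((\alpha))=1$. Also $\chi$ is trivial on ideals generated by rational integers. Thus $\chi$ is a ring class character unramified outside $2N_E$. Distinct $\phi$ give distinct $\chi$, and
\begin{equation}\label{twist}
\lambda\cdot(\phi\circ\tau)=\psi\chi\,\Nm^{-1}.
\end{equation}

Let $g$ be the weight two newform of the primitive character attached to $\psi\chi$. The character $\phi\circ\tau$ is unramified outside $2$. So the odd part of the level of $g$ is $N'$, and \eqref{twist} holds for the primitive characters on all ideals of odd norm. For all but finitely many $\phi$, the level of $g$ is divisible by $4$. Then $a_n(g)=0$ for even $n$, and (i) holds.

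Rohrlich's theorem \cite{Roh84} says that $L(\psi\chi,s)$ vanishes to order at most one at $s=1$ for all but finitely many anticyclotomic characters $\chi$ of finite order which are unramified outside a fixed finite set of primes. Choose $\phi_0$ so that (i) holds and $r(g)\le1$. By \cite{BFH90}, there is an imaginary quadratic field $K$, split at any prescribed finite set of primes, such that $L(g\otimes\chi_D,s)$ has order $1-r(g)$ at $s=1$. This gives (ii).
\end{proof}

Fix $\phi_0$, $g$ and $K$ as in the lemma. Then $K$ satisfies \eqref{H} for $g$ and for every $f_k$. Choose the odd part of $\mathfrak n$ once and for all. The Heegner points for $g$ and for all the forms $f_{k_0+24t}$ then form the same subset $|Z|\subset U$. The first step in the next proof is a case of the $p$-adic Waldspurger formula \cite{LZZ18}.

\begin{lemma}\label{nonzero}
We have $\sum_{x\in|Z|}\Theta_{\phi_0}(x)\ne0$.
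\end{lemma}

\begin{proof}
Let $\log_g$ be the $2$-adic logarithm on $J_0(2^aN')$ attached to $\omega_g=g\,dq/q$. For $x\in U$, put
\[
e(x):=\log_g(x-\infty)-\Theta_{\phi_0}(x).
\]
The abelian logarithm is analytic on open discs \cite[\S3]{KRZ16}, and $d\Theta_{\phi_0}=\omega_g$. So $e$ is constant on each residue disc of $U$.

On $U$, the correspondence $U_2$ sends $x$ to the divisor $\varphi^{-1}(x)=x_1+x_2$, and it sends $\infty$ to $2\infty$. It kills both $\omega_g$ and $\Theta_{\phi_0}$, since $a_n(g)=0$ for even $n$. Hence $e(x_1)+e(x_2)=0$. The points $x_1$ and $x_2$ lie in one residue disc, because $\varphi$ lifts Frobenius. Thus $e=0$, and
\[
\sum_{x\in|Z|}\Theta_{\phi_0}(x)=\log_g(y),\qquad y:=\sum_{x\in|Z|}(x-\infty).
\]

Let $A_g$ be the quotient of the Jacobian attached to $g$. By \eqref{gz} and Lemma \ref{weighttwo} (ii), the image of $y$ in $A_g$ has infinite order. Suppose that $\log_g(y)=0$. The $p$-adic analytic subgroup theorem \cite{FP15} says that if the logarithm of an algebraic point is nonzero and lies in a $\Qb$-subspace of the Lie algebra, then that subspace contains the Lie algebra of an algebraic subgroup of positive dimension. So $\omega_g$ vanishes on a nonzero abelian subvariety of $A_g$ over $\Qb$. Being an eigenform, it vanishes on the sum $A'$ of the Hecke translates of that subvariety.

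The coefficient field of $g$ acts on $A'$ up to isogeny. This field is totally real, so each of its embeddings occurs in $\Lie A'$. Each embedding occurs exactly once in $\Lie A_g$. Hence $A'=A_g$, contradicting $\omega_g\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{measure}, the formula
\[
\mu(\phi):=\sum_{x\in|Z|}\Theta_\phi(x)
\]
defines a bounded measure on $\Gamma\cong\Z_2$ with values in a finite extension of $\Q_2$. By Lemma \ref{nonzero}, it is nonzero. The Weierstrass preparation theorem shows that $\mu$ vanishes on only finitely many continuous characters of $\Gamma$. The characters $z\mapsto z^t$ are distinct. Therefore, for all but finitely many $k=k_0+24t$,
\[
\sum_{x\in|Z|}F_{f_k}(x)=\mu(z^t)\ne0.
\]
For these $k$, Corollary \ref{criterion} gives $r(f_k)\le1$, and the root number determines whether $r(f_k)$ is $0$ or $1$.
\end{proof}

\section{Newforms of $2$-power level and the proof of Theorem \ref{B}}

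Now $N'=1$, and $U$ is the disc $|1/j|\le1$. Let $\mathfrak m$ be the maximal ideal of the ring of integers of $\Qb_2$.

\begin{lemma}\label{congruence}
If $f$ is a newform of $2$-power level, then $F_f\equiv1/j\pmod{\mathfrak m}$ as $q$-series.
\end{lemma}

\begin{proof}
The semisimple mod $2$ Galois representation of $f$ is unramified outside $2$. By Tate's theorem \cite{Tat94}, every such two-dimensional representation is trivial. Thus $a_\ell(f)\equiv0$ for all odd primes $\ell$, and the Hecke recursion gives $a_{\ell^{b+1}}(f)\equiv a_{\ell^{b-1}}(f)$. For odd $n$, it follows that $a_n(f)\equiv1$ if $n$ is a square, and $a_n(f)\equiv0$ otherwise. By Jacobi's congruence for $\Delta$ and the congruence $E_4\equiv1\pmod2$,
\[
F_f\equiv\sum_{b\ge0}q^{(2b+1)^2}\equiv\Delta\equiv\frac{\Delta}{E_4^3}=\frac1j\pmod{\mathfrak m}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
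The prime $2$ splits in $K=\Q(\sqrt{-7})$, so \eqref{H} holds. The class number of $K$ is one, and $|Z|$ consists of a single point $x$, with $j(x)=-3375$. The coefficients of $F_f$ lie in a finite extension of $\Q_2$. By Lemma \ref{congruence}, the function $F_f-1/j$ therefore has norm less than $1$ on $U$. Hence
\[
F_f(x)\equiv-\frac1{3375}\equiv1\pmod{\mathfrak m}.
\]
In particular $F_f(x)\neq0$, and the theorem follows from Corollary \ref{criterion}.
\end{proof}

\end{document}
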